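\documentclass[oneside]{amsbook}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introproblem}{Problem}
\newtheorem*{introtheorem}{Theorem}
\newtheorem*{introcorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
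\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\title{Theta sums over ideal lattices and application to explicit
spherical cap discrepancy estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter
\begin{abstract}
On the sphere $\Sp^d$ of every dimension $d\geq4$ we construct an explicit
sequence whose first $N$ terms have spherical cap discrepancy
$O_{d,\eps}(N^{-\theta_d+\eps})$. Here $\theta_d\geq1/4$ for all $d$,
$\theta_d=1/3$ for $d\equiv0,1\pmod4$, and $\theta_d\to1/3$ as $d\to\infty$.
The exponents previously known for explicit constructions tend to zero with
the dimension. Beck's probabilistic exponent $1/2+1/(2d)$ is not reached.
The sequence is obtained by stereographic projection from a union of lattices
attached to two CM fields. The proof rests on a mean square estimate for theta
sums over principal ideal lattices, uniform in the phase, and on
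Beurling--Selberg approximation of sets that move with the lattice. As an
application, spherical caps in any fixed dimension admit pseudorandom
generators with error $\delta$ and seed length at most
$(4+o(1))\log_2(1/\delta)$.
\end{abstract}
\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}

Well-distributed finite sets on a sphere are needed in discrepancy theory,
in numerical integration, and in derandomization. Let $\sigma$ be the
normalized surface measure of $\Sp^d\subset\R^{d+1}$. The classical measure
of uniformity of points $p_1,\ldots,p_N\in\Sp^d$ is the
\emph{spherical cap discrepancy}
$$
D_N:=\sup_{C}\left|\frac{\#\{j\leq N:p_j\in C\}}{N}-\sigma(C)\right|,
$$
where $C$ runs over the closed caps. Beck \cite{BeckLower,BeckUpper} proved
that its least possible value satisfies
$$
N^{-\frac12-\frac1{2d}}\ll_d\inf D_N\ll_d N^{-\frac12-\frac1{2d}}\sqrt{\log N};
$$
see \cite{BilykBrauchart} for a recent proof of the lower bound. The upper
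bound is probabilistic, and it is a long-standing problem to find explicit
configurations of comparable quality \cite{ABD,BrauchartGrabner}. By
\emph{explicit} we mean given by a formula, with no random choice and no search.
This excludes algorithms that derandomize the probabilistic proof by keeping
track of all caps \cite{Chazelle}.

On $\Sp^2$, Lubotzky, Phillips, and Sarnak \cite{LPS} obtained
$D_N\ll N^{-1/3}(\log N)^{2/3}$ for Hecke orbits. Aistleitner, Brauchart, and
Dick \cite{ABD} reached $N^{-1/2}$, and the same order holds for the HEALPix
points \cite{FHM}. Beltr\'an, Marzo, and Ortega-Cerd\`a \cite{BMO} recently
found explicit points on $\Sp^2$ that are optimal for the $L^2$ version of the
discrepancy.

Much less is known in higher dimensions. Choosing one point in each cell of an
equal-area partition with small diameters \cite{Leopardi} gives
$D_N\ll_dN^{-1/d}$. The integer points on a large sphere are very well
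distributed in caps with a Diophantine centre, by the work of Magyar
\cite{Magyar}, but their concentration on rational hyperplanes limits the
exponent of $D_N$ to $O(1/d)$. Better exponents come from pseudorandom
generators, since a generator for caps with seed length $r$ and error $\delta$
is a configuration of $2^r$ points with discrepancy at most $\delta$. After
earlier work including \cite{KRS}, Kothari and Meka \cite{KothariMeka}
achieved the seed length $O(\log d+\log(1/\delta)\log\log(1/\delta))$. They
also record, in \cite[Section 3]{KothariMeka}, that generators for small-space
computation give $O(\log d\cdot\log(1/\delta))$. For fixed $d$, these results
amount to
$$
D_N\ll_dN^{-c/\log\log N}\qquad\text{and}\qquad D_N\ll_d N^{-c/\log d},
$$
respectively, with an absolute constant $c>0$.

Thus the optimal exponent always exceeds $1/2$, while every explicit exponent
known to us tends to $0$ as $d\to\infty$. This leaves the following
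qualitative form of the problem.

\begin{introproblem}
Is there an absolute constant $c>0$ such that every sphere $\Sp^d$ carries
explicit $N$-point configurations with $D_N\ll_dN^{-c}$?
\end{introproblem}

Our main result gives a positive answer. Since $1/d\geq1/3$ for $d\leq3$, only
the dimensions $d\geq4$ are in question. Put $m:=\lfloor d/2\rfloor$ and
\begin{equation}\label{exponent}
\theta_d:=\frac{m}{6\lceil m/2\rceil}=
\begin{cases}
\dfrac13,&d\equiv0,1\pmod4,\\[3mm]
\dfrac13-\dfrac1{3(m+1)},&d\equiv2,3\pmod4.
\end{cases}
\end{equation}

\begin{introtheorem}[Theorem \ref{main}]
Let $d\geq4$. The explicit sequence $(p_j)_{j\geq1}$ on $\Sp^d$ given in
Definition \ref{sequence} satisfies, for every $\eps>0$ and every $N\geq1$,
$$
D_N\ll_{d,\eps}N^{-\theta_d+\eps}.
$$
In particular, $D_N\ll_{d,\eps}N^{-1/4+\eps}$ for every $d\geq4$.
\end{introtheorem}

We have $\theta_d>1/d$ for all $d\geq4$, and the limiting value $1/3$ is the
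exponent of Lubotzky, Phillips, and Sarnak on $\Sp^2$. For $d\equiv1\pmod4$ it
is the exact exponent of our sequence, by Proposition \ref{sharp}. The theorem
falls short of Beck's bound, and the problem of attaining that bound explicitly
remains open.

In the language of generators, the theorem removes both the factor
$\log\log(1/\delta)$ and the factor $\log d$ from the dependence on the error.
The price is an additive term depending on $d$, which we do not estimate.

\begin{introcorollary}[Corollary \ref{generator}]
Let $d\geq4$ and $\eta>0$. For $0<\delta<1$, the map $j\mapsto p_j$ gives a
generator for the caps of $\Sp^d$ with error $\delta$ and seed length
$$
\bigl(\theta_d^{-1}+\eta\bigr)\log_2(1/\delta)+O_{d,\eta}(1).
$$
\end{introcorollary}

We now describe the construction. Stereographic projection turns caps into
regions bounded by spheres or hyperplanes, and so leads to exponential sums
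with phases $s|z|^2+\langle\xi,z\rangle$. Any single lattice resonates with
some of these phases. We therefore superpose about $K$ lattices, each with
about $K^2$ points in the unit ball, chosen so that a given phase resonates
with very few of them.

Let $L\subset\CC^k$ be the order of a CM field defined in Section
\ref{fields}, and list by increasing norm the elements
$\alpha_1,\alpha_2,\ldots$ of $L$ whose conjugates have comparable size. Let
$\Delta(\alpha;s,\xi)$ be the error made when
$\exp(-\pi|z|^2)e(s|z|^2+\langle\xi,z\rangle)$ is integrated by summing over
the dual lattice of $\alpha L$. The arithmetic input is square-root
cancellation in mean square, for every individual phase.

\begin{introtheorem}[Theorem \ref{mean}]
For all $K\geq1$, $s\in\R$, $\xi\in\CC^k$, and $\eps>0$,
$$
\sum_{K\leq\ell<2K}|\Delta(\alpha_\ell;s,\xi)|^2
\ll_{k,\eps}(K+|s|+|\xi|)^{\eps}.
$$
\end{introtheorem}

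We split $\CC^m$ into two factors of nearly equal dimension and use the same
index $\ell$ in both. For equal factors, the Cauchy--Schwarz inequality then
gives a mean error of about $K^{-1}$ from about $K^3$ points, which explains
the exponent $1/3$. The density of $\sigma$ in the stereographic chart, and the
last coordinate when $d$ is odd, are supplied by a Halton sequence indexed by
$\ell$. The set in which lattice points are counted therefore changes with
$\ell$. It does so within two fixed families of level sets, so that the
frequencies of its majorant and minorant do not depend on $\ell$.

Several of the tools are classical. The use of a divisor bound to show that a
linear frequency resonates with few lattices goes back to Kaufman's
construction of Salem sets \cite{Kaufman}. Fraser and Hambrook
\cite{FraserHambrook} carried it over to number fields, and their work is the
closest precedent for our treatment of linear phases. The majorization of a
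theta sum by a Gaussian sum over a lattice of twice the rank is a form of Weyl
differencing used in the lattice point problem for ellipsoids; see
\cite{Gotze}. The one-sided approximations are those of Beurling and Selberg
\cite{Vaaler}. Acceptance and rejection driven by a low-discrepancy sequence
was studied by Zhu and Dick \cite{ZhuDick}.

\section*{Organization of the manuscript}
Chapter \ref{notation} sets up the lattices, the number fields, and the charts
of the sphere. Chapter \ref{theta} contains the mean value estimates for theta
sums. In Chapter \ref{moving} they are converted into lattice point estimates
for moving sets. In Chapter \ref{sphere} we define the sequence, bound its
discrepancy, and give the applications. The elementary arithmetic and geometric
lemmas used along the way are proved in the two appendices.

\chapter{Notation and conventions}\label{notation}

\section{Euclidean spaces and lattices}
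We write $e(t):=\exp(2\pi it)$. We identify $\CC^k$ with $\R^{2k}$, with inner
product $\langle z,z'\rangle:=\Re\sum_jz_j\overline{z'_j}$ and Euclidean norm
$|z|$. Products of vectors are taken coordinatewise. The Fourier transform is
$$
\widehat f(\xi):=\int f(x)e(-\langle x,\xi\rangle)\,dx.
$$
The dual of a lattice $\Lambda$ is
$\Lambda^*:=\{\nu:\langle\nu,x\rangle\in\Z\text{ for all }x\in\Lambda\}$. For a
Schwartz function $f$, the Poisson summation formula reads
\begin{equation}\label{poisson}
\covol(\Lambda)\sum_{x\in\Lambda}f(x+x_0)
=\sum_{\nu\in\Lambda^*}\widehat f(\nu)e(\langle\nu,x_0\rangle).
\end{equation}

\section{Number fields}\label{fields}
For $k\geq1$, consider the polynomial
$$
f_k(X):=\prod_{j=1}^k(X-4j)-2.
$$
It is Eisenstein at $2$, hence irreducible. Its roots
$\lambda_1<\cdots<\lambda_k$ are real. This is clear for $k=1$, and for
$k\geq2$ the signs of $f_k(2),f_k(6),\ldots,f_k(4k+2)$ alternate. Let $\lambda$
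be a root, and put
$$
\OO=\OO_k:=\Z[\lambda],\qquad L=L_k:=\OO\oplus i\OO.
$$
The substitutions $\lambda\mapsto\lambda_j$ identify $\OO$ with a lattice in
$\R^k$ and $L$ with a lattice in $\CC^k$, compatibly with multiplication. For
$0\neq\alpha\in L$ with coordinates $\alpha^{(1)},\ldots,\alpha^{(k)}$, the norm
$$
\Nm\alpha:=\prod_{j=1}^k|\alpha^{(j)}|^2
$$
is a positive integer, and $\covol(\alpha L)=\covol(L)\Nm\alpha$. In particular,
\begin{equation}\label{one}
\max_j|\alpha^{(j)}|\geq1\qquad(0\neq\alpha\in L).
\end{equation}
The inner product on $\OO$ is the trace form, which is integral. Hence
$\OO\subset\OO^*$, and the index $A:=[\OO^*:\OO]$ satisfies $A\OO^*\subset\OO$.

Call a nonzero $\alpha\in L_k$ \emph{balanced} if
$\max_j|\alpha^{(j)}|\leq2\min_j|\alpha^{(j)}|$. The \emph{balanced sequence}
$(\alpha_\ell)_{\ell\geq1}$ of $L_k$ lists each balanced element once, in order
of nondecreasing norm. Ties are broken lexicographically in the basis
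$1,\ldots,\lambda^{k-1},i,\ldots,i\lambda^{k-1}$.

The balanced elements of norm at most $X\geq1$ include $1$. They are the
nonzero points of $L_k$ in the dilate by $X^{1/(2k)}$ of a fixed bounded set
with nonempty interior. Their number is therefore $\asymp_kX$, and it follows
that
\begin{equation}\label{size}
\Nm\alpha_\ell\asymp_k\ell,\qquad
|\alpha_\ell^{(j)}|\asymp_k\ell^{1/(2k)}\quad(1\leq j\leq k).
\end{equation}

\section{The sphere}
Fix $d\geq4$, and put
$$
m:=\lfloor d/2\rfloor,\qquad k_1:=\lceil m/2\rceil,\qquad
k_2:=\lfloor m/2\rfloor,\qquad\gamma:=\frac{k_1-k_2}{2k_1}.
$$
Then $k_2\geq1$, $0\leq\gamma\leq1/4$, and the exponent \eqref{exponent} is
$\theta_d=(1-\gamma)/3$. For odd $d$ we write the points of $\R^d$ as
$x=(z,y)\in\CC^m\times\R$. For even $d$ we identify $\R^d$ with
$\CC^m\times\{0\}$ and use the same notation with $y=0$.

A cap is a set $C=\{p\in\Sp^d:\langle p,v\rangle\geq t\}$ with $v\in\Sp^d$ and
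$t\in[-1,1]$. The inverse stereographic projections
$$
\Phi_\pm(x):=\frac{\bigl(2x,\ \pm(1-|x|^2)\bigr)}{1+|x|^2}
$$
map the closed unit ball of $\R^d$ onto the two hemispheres, with Jacobian
$2^d(1+|x|^2)^{-d}$. Let $\mathcal Q$ be the space of real polynomials
\begin{equation}\label{quadric}
Q(x)=a|x|^2+\langle b,z\rangle+b'y+c,\qquad a,b',c\in\R,\quad b\in\CC^m,
\end{equation}
and for $Q\in\mathcal Q$ put
$$
M(Q):=\int_{\{|x|\leq1,\ Q(x)\geq0\}}(1+|x|^2)^{-d}\,dx.
$$
Given a cap $C$, the polynomials
$Q_\pm(x):=(1+|x|^2)(\langle\Phi_\pm(x),v\rangle-t)$ belong to $\mathcal Q$.
With a constant $c_d>0$ depending only on $d$, we have
\begin{equation}\label{chart}
\Phi_\pm(x)\in C\iff Q_\pm(x)\geq0,\qquad M(Q_+)+M(Q_-)=c_d\,\sigma(C).
\end{equation}

\section{The Halton sequence}
If $\ell=\sum_{r\geq0}\ell_rp^r$ is the expansion of $\ell\geq1$ in base $p$,
put $\phi_p(\ell):=\sum_{r\geq0}\ell_rp^{-r-1}\in(0,1)$. By Halton's theorem
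\cite{Halton}, see also \cite[Theorem 3.6]{Niederreiter},
\begin{equation}\label{halton}
\#\{\ell\leq K:\phi_2(\ell)\in U,\ \phi_3(\ell)\in V\}
=K|U||V|+O\bigl((\log2K)^2\bigr)
\end{equation}
uniformly over all intervals $U,V\subset[0,1]$, with or without their
endpoints. We set
$$
u_\ell:=\phi_2(\ell),\qquad
y_\ell:=\begin{cases}2\phi_3(\ell)-1,&d\text{ odd},\\0,&d\text{ even}.\end{cases}
$$

\section{Landau notation}
The constants implied by $O$, $\ll$, $\gg$, and $\asymp$ may depend on the
dimension in use and on $\eps$, and on nothing else. An estimate containing
$\eps$ is asserted for every $\eps>0$, and in proofs we rename a bounded
multiple of $\eps$ as $\eps$. The letter $K$ always denotes a positive integer.

\chapter{Theta sums over ideal lattices}\label{theta}

This chapter estimates the error of lattice quadrature for a Gaussian with a
quadratic phase. For $s\in\R$ and $\xi\in\CC^k$, put
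$$
g_{s,\xi}(z):=\exp(-\pi|z|^2)\,e\bigl(s|z|^2+\langle\xi,z\rangle\bigr),
\qquad\tau:=1-2is,\qquad S:=|\tau|\geq1.
$$
Then
\begin{equation}\label{ghat}
\widehat g_{s,\xi}(\nu)=\tau^{-k}\exp\left(-\frac{\pi|\nu-\xi|^2}{\tau}\right),
\qquad
|\widehat g_{s,\xi}(\nu)|=S^{-k}\exp\left(-\frac{\pi|\nu-\xi|^2}{S^2}\right).
\end{equation}
For $0\neq\alpha\in L=L_k$, define
$$
\Theta(\alpha):=\sum_{\nu\in\alpha L}\widehat g_{s,\xi}(\nu),\qquad
\Delta(\alpha)=\Delta(\alpha;s,\xi):=\Theta(\alpha)-\widehat g_{s,\xi}(0).
$$

\section{A pointwise bound}
We first bound $\Theta(\alpha)$ by a quantity that is independent of $\xi$ and
involves only the totally real element $\alpha\overline\alpha$.

\begin{lemma}\label{weyl}
Let $0\neq\alpha\in L$ and $q:=\alpha\overline\alpha\in\OO$, with coordinates
$q_j=|\alpha^{(j)}|^2$. Then $|\Theta(\alpha)|\ll(\Nm\alpha)^{-1/2}R(q)$, where
$$
R(q):=\sum_{h\in\OO}\sum_{w\in\OO^*}
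\exp\Biggl(-\frac\pi2\sum_{j=1}^k\frac{(q_jh_j+2sw_j)^2+w_j^2}{q_j}\Biggr).
$$
\end{lemma}

\begin{proof}
Write $\xi=\alpha(\eta+i\eta')$ with $\eta,\eta'\in\R^k$. Since
$L=\OO\oplus i\OO$, formula \eqref{ghat} gives
$$
\Theta(\alpha)=\tau^{-k}\vartheta(\eta)\vartheta(\eta'),\qquad
\vartheta(\eta):=\sum_{a\in\OO}
\exp\Biggl(-\frac\pi\tau\sum_{j=1}^kq_j(a_j-\eta_j)^2\Biggr).
$$
It suffices to prove $|\vartheta(\eta)|^2\ll S^k(\Nm\alpha)^{-1/2}R(q)$ for all
$\eta\in\R^k$.

Expand $\vartheta(\eta)\overline{\vartheta(\eta)}$ with summation variables
$a+h$ and $a$, and put $x:=a+h/2-\eta$. As $1/\tau=(1+2is)/S^2$, we have
$$
\frac{(x_j+h_j/2)^2}{\tau}+\frac{(x_j-h_j/2)^2}{\overline\tau}
=\frac{2x_j^2+h_j^2/2+4isx_jh_j}{S^2}.
$$
Therefore
$$
|\vartheta(\eta)|^2=\sum_{h\in\OO}
\exp\Biggl(-\frac{\pi}{2S^2}\sum_jq_jh_j^2\Biggr)
\sum_{a\in\OO}\varphi_h(a+h/2-\eta),
$$
where
\begin{align*}
\varphi_h(x)&:=\prod_j\exp\left(-\frac{2\pi q_jx_j^2}{S^2}\right)
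e\left(-\frac{2sq_jh_jx_j}{S^2}\right),\\
\widehat\varphi_h(w)&=\prod_j\frac{S}{\sqrt{2q_j}}
\exp\Biggl(-\frac{\pi S^2}{2q_j}\Bigl(w_j+\frac{2sq_jh_j}{S^2}\Bigr)^2\Biggr).
\end{align*}
Apply \eqref{poisson} to the sum over $a$ and take absolute values. Since
$S^2=1+4s^2$,
$$
\frac{q_jh_j^2}{S^2}+\frac{S^2}{q_j}\Bigl(w_j+\frac{2sq_jh_j}{S^2}\Bigr)^2
=q_jh_j^2+4sh_jw_j+\frac{S^2w_j^2}{q_j}
=\frac{(q_jh_j+2sw_j)^2+w_j^2}{q_j}.
$$
The required bound follows from $\prod_jq_j=\Nm\alpha$.
\end{proof}

\section{Mean values over balanced elements}

\begin{theorem}\label{mean}
Let $(\alpha_\ell)$ be the balanced sequence of $L_k$. Let $K\geq1$, $s\in\R$,
and $\xi\in\CC^k$, and put $H:=K+|s|+|\xi|$. Then
\begin{enumerate}
\item $\displaystyle\sum_{K\leq\ell<2K}|\Delta(\alpha_\ell;s,\xi)|\ll S^kH^\eps$,
\item $\displaystyle\sum_{K\leq\ell<2K}|\Delta(\alpha_\ell;s,\xi)|^2\ll H^\eps$.
\end{enumerate}
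\end{theorem}

\begin{proof}
In this proof $\ell$ runs over $K\leq\ell<2K$. Put $n:=K^{1/(2k)}\geq1$. By
\eqref{size}, there is a constant $0<c_1\leq1$, depending only on $k$, such that
\begin{equation}\label{c1}
c_1n\leq|\alpha_\ell^{(j)}|\ll n\qquad(1\leq j\leq k).
\end{equation}
The elements $\alpha_\ell$ are distinct, so Lemma \ref{divisor} gives
\begin{equation}\label{few}
\#\{\ell:\nu\in\alpha_\ell L\}\ll(n|\nu|)^\eps\qquad(0\neq\nu\in L).
\end{equation}

For (1), exchange the order of summation and use \eqref{ghat}, \eqref{few}, and
the inequality $|\nu|\ll H(1+|\nu-\xi|/S)$. This gives
$$
\sum_\ell|\Delta(\alpha_\ell)|
\ll H^\eps S^{-k}\sum_{\nu\in L}\exp\left(-\frac{|\nu-\xi|^2}{S^2}\right)
\ll H^\eps S^{k},
$$
where the last step is Lemma \ref{gauss}.

For (2), suppose first that $S\leq4n$. By \eqref{one} and \eqref{c1}, distinct
points of $\alpha_\ell L$ are at distance at least $c_1n$. Hence \eqref{ghat}
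and Lemma \ref{gauss} give $|\Delta(\alpha_\ell)|\ll S^{-k}$, and (2) follows
from (1).

Suppose now that $S>4n$, and write $q_\ell:=\alpha_\ell\overline{\alpha_\ell}$.
Since $|\widehat g_{s,\xi}(0)|\leq S^{-k}\leq n^{-k}$, Lemma \ref{weyl} gives
\begin{equation}\label{DeltaR}
|\Delta(\alpha_\ell)|\ll n^{-k}\bigl(1+R(q_\ell)\bigr).
\end{equation}
Choose $s_0\in\Z$ with $|2s-s_0|\leq1/2$. As $|2s|\geq S-1>3n$, we have
$|s_0|>n$. Consider the lattices
$$
\Gamma_\ell:=\{(w,v)\in\OO^2:v-s_0w\in q_\ell\OO\}\subset\R^{2k}.
$$
Call a vector $(w,v)\in\OO^2$ \emph{short} if $0<|(w,v)|\leq c_1n/2$, and let
$r_\ell$ be the number of short vectors in $\Gamma_\ell$.

The map $(h,w)\mapsto A\,(w,q_\ell h+s_0w)$ is an injection of
$\OO\times\OO^*$ into $\Gamma_\ell$. The squared length of the image of $(h,w)$
is $\ll|w|^2+|q_\ell h+2sw|^2$, and the coordinates of $q_\ell$ are $\ll n^2$.
Hence, for a constant $c_2>0$ depending only on $k$,
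\begin{equation}\label{Rr}
R(q_\ell)\leq\sum_{(w,v)\in\Gamma_\ell}
\exp\left(-\frac{c_2|(w,v)|^2}{n^2}\right)\ll1+r_\ell.
\end{equation}
Here we applied Lemma \ref{gauss}, noting that a ball of radius $c_1n/4$
contains at most $1+r_\ell$ points of $\Gamma_\ell$. We need two properties of
short vectors.

\emph{(a) Two short vectors $(w,v)$ and $(w',v')$ of the same lattice
$\Gamma_\ell$ satisfy $wv'=w'v$.} Indeed,
$$
wv'-w'v=w(v'-s_0w')-w'(v-s_0w)=q_\ell\,x\qquad\text{for some }x\in\OO.
$$
Every coordinate of the left side is at most $c_1^2n^2/4$ in absolute value,
while every coordinate of $q_\ell$ is at least $c_1^2n^2$. Thus all coordinates
of $x$ have absolute value less than $1$, and $x=0$ by \eqref{one}.

\emph{(b) A short vector $(w,v)$ lies in $\Gamma_\ell$ for $O(H^\eps)$ values of
$\ell$.} Put $\nu:=v-s_0w$. If $\nu=0$, then $w\neq0$, and \eqref{one} gives
$|v|=|s_0||w|>n$, which is impossible for a short vector. So
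$0<|\nu|\ll H^2$. If $(w,v)\in\Gamma_\ell$, then
$\nu\in q_\ell\OO\subset\alpha_\ell L$, and \eqref{few} applies.

The sum $\sum_\ell r_\ell^2$ counts the triples formed by an index $\ell$ and
two short vectors of $\Gamma_\ell$. By (a), (b), and Lemma \ref{energy},
$$
\sum_\ell r_\ell^2\ll H^\eps\,
\#\{(w,v,w',v')\in\OO^4:|w|,|v|,|w'|,|v'|\leq n,\ wv'=w'v\}
\ll H^\eps n^{2k}.
$$
Since $K=n^{2k}$, the bounds \eqref{DeltaR} and \eqref{Rr} now give
$$
\sum_\ell|\Delta(\alpha_\ell)|^2\ll n^{-2k}\Bigl(K+\sum_\ell r_\ell^2\Bigr)
\ll H^\eps,
$$
as required.
\end{proof}

\section{Products of two ideal lattices}

\begin{definition}\label{lattices}
Let $(\alpha_\ell)$ and $(\beta_\ell)$ be the balanced sequences of $L_{k_1}$
and $L_{k_2}$. For $\ell\geq1$, put
$$
\Lambda_\ell:=\bigl(\alpha_\ell L_{k_1}\times\beta_\ell L_{k_2}\bigr)^*
=\overline{\alpha_\ell}^{\,-1}L_{k_1}^*\times
\overline{\beta_\ell}^{\,-1}L_{k_2}^*\subset\CC^m,
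\qquad\omega_\ell:=\frac1{\covol(\Lambda_\ell)}.
$$
For a function $f$ on $\CC^m$, define the quadrature error
$$
E_\ell(f):=\frac1{\omega_\ell}\sum_{z\in\Lambda_\ell}f(z)-\int_{\CC^m}f(z)\,dz.
$$
\end{definition}

The density $\omega_\ell$ is a fixed multiple of $\Nm\alpha_\ell\Nm\beta_\ell$.
By \eqref{size},
\begin{equation}\label{weights}
\omega_1\leq\omega_2\leq\cdots,\qquad\omega_\ell\asymp\ell^2,\qquad
W_K:=\sum_{\ell\leq K}\omega_\ell\asymp K^3.
\end{equation}
Fix a smooth function $\chi:\CC^m\to[0,1]$ that equals $1$ for $|z|\leq1$ and
vanishes for $|z|\geq2$, and put
$\chi_{s,\xi}(z):=\chi(z)e(s|z|^2+\langle\xi,z\rangle)$.

\begin{proposition}\label{product}
For all $K\geq1$, $s\in\R$, and $\xi\in\CC^m$,
$$
\sum_{K\leq\ell<2K}|E_\ell(\chi_{s,\xi})|\ll K^\gamma(K+|s|+|\xi|)^\eps.
$$
\end{proposition}

\begin{proof}
Put $H:=K+|s|+|\xi|$. We first prove the estimate with the Gaussian
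$g_{s,\xi}$ on $\CC^m$ in place of $\chi_{s,\xi}$. Write
$\xi=(\xi_1,\xi_2)\in\CC^{k_1}\times\CC^{k_2}$, so that
$g_{s,\xi}=g_{s,\xi_1}\otimes g_{s,\xi_2}$. Set
$$
G_1:=\widehat g_{s,\xi_1}(0),\quad G_2:=\widehat g_{s,\xi_2}(0),\quad
\Delta_{1,\ell}:=\Delta(\alpha_\ell;s,\xi_1),\quad
\Delta_{2,\ell}:=\Delta(\beta_\ell;s,\xi_2).
$$
Then $|G_1|\leq S^{-k_1}$ and $|G_2|\leq S^{-k_2}$, and \eqref{poisson} gives
$$
E_\ell(g_{s,\xi})
=\Delta_{1,\ell}\Delta_{2,\ell}+G_1\Delta_{2,\ell}+G_2\Delta_{1,\ell}.
$$
By the Cauchy--Schwarz inequality and Theorem \ref{mean}(2), the first term
contributes $O(H^\eps)$ to the sum over $K\leq\ell<2K$. By Theorem
\ref{mean}(1), the second contributes $O(S^{k_2-k_1}H^\eps)=O(H^\eps)$. For the
third, the two parts of Theorem \ref{mean} give
$$
\sum_{K\leq\ell<2K}|\Delta_{1,\ell}|
\ll H^\eps\min\bigl(S^{k_1},K^{1/2}\bigr)
\leq H^\eps\bigl(S^{k_1}\bigr)^{k_2/k_1}\bigl(K^{1/2}\bigr)^{1-k_2/k_1}
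=H^\eps S^{k_2}K^\gamma,
$$
so it contributes $O(K^\gamma H^\eps)$.

Now let $\psi$ be the Fourier transform of $\chi(z)\exp(\pi|z|^2)$. It is a
Schwartz function, and
$$
\chi_{s,\xi}=\int_{\CC^m}\psi(\eta)\,g_{s,\xi+\eta}\,d\eta.
$$
Consequently,
$$
\sum_{K\leq\ell<2K}|E_\ell(\chi_{s,\xi})|
\ll K^\gamma\int_{\CC^m}|\psi(\eta)|(H+|\eta|)^\eps\,d\eta\ll K^\gamma H^\eps,
$$
which is the assertion.
\end{proof}

\chapter{Beurling--Selberg approximation for moving sets}\label{moving}

We now pass from exponential sums to the number of points of $\Lambda_\ell$ in
a set $\Omega_\ell$ that depends on $\ell$.

\section{Majorants and minorants of an interval}
We use the following theorem of Selberg; see \cite{Vaaler} or
\cite[Chapter 1]{Montgomery}.

\begin{theorem}[Selberg]\label{selberg}
Let $I\subset\R$ be a compact interval and $T>0$. There exist continuous
integrable functions $B_I^\pm:\R\to\R$, with Fourier transforms supported in
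$[-T,T]$, such that
$$
B_I^-\leq\ind_I\leq B_I^+,\qquad\int_\R|B_I^\pm-\ind_I|=\frac1T.
$$
\end{theorem}

Suppose that $T\geq1$ and $I\subset[-3,3]$. Comparison with the Fourier
transform of $\ind_I$ shows that, for $|t|\leq T$,
\begin{equation}\label{coeff}
|\widehat{B_I^\pm}(t)|\leq\frac1T+\min\left(6,\frac1{\pi|t|}\right)
\ll\frac1{1+|t|}.
\end{equation}
The Fourier transform of $B_I^+-B_I^-$ is bounded by $2/T$ and supported in
$[-T,T]$. Hence $B_I^+-B_I^-\leq4$, and
\begin{equation}\label{bounded}
0\leq B_I^+\leq5.
\end{equation}

\section{Lattice points in a family of sets}

\begin{proposition}\label{count}
Let $P(z)=a|z|^2+\langle b,z\rangle$, where $a\in\R$, $b\in\CC^m$, and
$\max(|a|,|b|)=1$. For each $\ell\geq1$, let $I_\ell\subset[-3,3]$ and
$J_\ell\subset[-1,1]$ be compact intervals, and put
$$
\Omega_\ell:=\{z\in\CC^m:P(z)\in I_\ell,\ |z|^2\in J_\ell\}.
$$
Then, uniformly in $P$ and in the intervals,
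$$
\sum_{\ell\leq K}\bigl|\#(\Lambda_\ell\cap\Omega_\ell)
-\omega_\ell\vol(\Omega_\ell)\bigr|\ll K^{2+\gamma+\eps}.
$$
\end{proposition}

\begin{proof}
The summand equals $\omega_\ell|E_\ell(\ind_{\Omega_\ell})|$. By
\eqref{weights} and a dyadic decomposition, it is enough to prove
\begin{equation}\label{dyadic}
\sum_{K\leq\ell<2K}|E_\ell(\ind_{\Omega_\ell})|\ll K^{\gamma+\eps}.
\end{equation}
Take $T:=K$ in Theorem \ref{selberg}. For a given $\ell$, abbreviate
$$
F:=\ind_{I_\ell}(P(z)),\quad F^\pm:=B_{I_\ell}^\pm(P(z)),\qquad
G:=\ind_{J_\ell}(|z|^2),\quad G^\pm:=B_{J_\ell}^\pm(|z|^2).
$$
Following Selberg's construction for a box, put
$$
f_\ell^+:=\chi F^+G^+,\qquad f_\ell^-:=\chi\,(F^-G^++F^+G^--F^+G^+).
$$
Since $(F^+-F)(G^+-G)\geq0$ and $F^+,G^+\geq0$, we have
$$
F^+G^+\geq FG\geq FG^++F^+G-F^+G^+\geq F^-G^++F^+G^--F^+G^+.
$$
The set $\Omega_\ell$ lies in the unit ball, so $\chi FG=\ind_{\Omega_\ell}$.
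Thus $f_\ell^-\leq\ind_{\Omega_\ell}\leq f_\ell^+$, and
\begin{equation}\label{sandwich}
|E_\ell(\ind_{\Omega_\ell})|\leq|E_\ell(f_\ell^+)|+|E_\ell(f_\ell^-)|
+\int_{\CC^m}(f_\ell^+-f_\ell^-).
\end{equation}

By \eqref{bounded},
$$
f_\ell^+-f_\ell^-\leq5\chi\,(F^+-F^-)+5\chi\,(G^+-G^-).
$$
By Lemma \ref{density}, the images of the measure $\chi\,dz$ under $P$ and
under $z\mapsto|z|^2$ have densities that are $O(1)$. The integral in
\eqref{sandwich} is therefore $O(1/T)$, and its total contribution to
\eqref{dyadic} is $O(1)$.

By Fourier inversion and \eqref{coeff},
$$
f_\ell^\pm=\int_{-T}^T\int_{-T}^Tc_\ell^\pm(t,t')\,\chi_{ta+t',\,tb}\,dt\,dt',
\qquad|c_\ell^\pm(t,t')|\ll\frac1{(1+|t|)(1+|t'|)}.
$$
Neither the function $\chi_{ta+t',\,tb}$ nor the bound for the coefficient
depends on $\ell$. Proposition \ref{product} therefore gives
\begin{align*}
\sum_{K\leq\ell<2K}|E_\ell(f_\ell^\pm)|
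&\ll\int_{-T}^T\int_{-T}^T\sum_{K\leq\ell<2K}|E_\ell(\chi_{ta+t',\,tb})|\,
\frac{dt\,dt'}{(1+|t|)(1+|t'|)}\\
&\ll K^{\gamma+\eps}(\log2K)^2.
\end{align*}
This proves \eqref{dyadic}.
\end{proof}

\chapter{Equidistribution on the sphere}\label{sphere}

In this chapter each lattice $\Lambda_\ell$ is cut off at a radius determined
by $u_\ell$ and placed at the height $y_\ell$. After summation over $\ell$, the
cutoffs reproduce the density of $\sigma$ in the stereographic charts.

\section{Construction of the sequence}

\begin{definition}\label{sequence}
For $\ell\geq1$, let
$$
Y_\ell:=\bigl\{x=(z,y_\ell):z\in\Lambda_\ell,\ |x|\leq1,\
u_\ell\leq(1+|x|^2)^{-d}\bigr\}\subset\R^d.
$$
The \emph{$\ell$-th block} is the list of the $2\,\#Y_\ell$ points $\Phi_+(x)$
and $\Phi_-(x)$ with $x\in Y_\ell$. The sequence $(p_j)_{j\geq1}$ on $\Sp^d$ is
the concatenation of the blocks for $\ell=1,2,\ldots$.
\end{definition}

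The order within a block plays no role; one may take the lexicographic order.
Repeated terms are counted with multiplicity.

For $Q\in\mathcal Q$, define the slices
$$
\Omega_\ell(Q):=\{z\in\CC^m:|z|^2+y_\ell^2\leq\rho_\ell,\ Q(z,y_\ell)\geq0\},
\qquad\rho_\ell:=\min\bigl(1,u_\ell^{-1/d}-1\bigr).
$$
Then
\begin{equation}\label{slices}
\#\{x\in Y_\ell:Q(x)\geq0\}=\#\bigl(\Lambda_\ell\cap\Omega_\ell(Q)\bigr).
\end{equation}
The next lemma adds up the volumes of these slices.

\begin{lemma}\label{volume}
Uniformly in $Q\in\mathcal Q$,
$$
\sum_{\ell\leq K}\omega_\ell\vol\Omega_\ell(Q)
=2^{2m-d}\,W_K\,M(Q)+O\bigl(K^2(\log2K)^2\bigr).
$$
\end{lemma}

\begin{proof}
Write $Q$ as in \eqref{quadric}. Let $\mu$ be the surface measure on the unit
sphere of $\CC^m$. For $0<\rho\leq1$ and $y^2<\rho$, put
$$
h_\rho(y):=\tfrac12(\rho-y^2)^{m-1}\,
\mu\Bigl\{\zeta:a\rho+c+b'y+\sqrt{\rho-y^2}\,\langle b,\zeta\rangle\geq0\Bigr\},
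$$
and put $h_\rho(y):=0$ for $y^2\geq\rho$. Polar coordinates in $z$, with the
substitution $\rho=|z|^2+y_\ell^2$, give
\begin{equation}\label{polar}
\vol\Omega_\ell(Q)=\int_0^1\ind_{U_\rho}(u_\ell)\,h_\rho(y_\ell)\,d\rho,
\qquad U_\rho:=[0,(1+\rho)^{-d}].
\end{equation}
The same substitution gives
\begin{equation}\label{polarM}
M(Q)=\begin{cases}
\displaystyle\int_0^1|U_\rho|\,h_\rho(0)\,d\rho,&d\text{ even},\\[3mm]
\displaystyle\int_0^1|U_\rho|\int_{-1}^1h_\rho(y)\,dy\,d\rho,&d\text{ odd}.
\end{cases}
\end{equation}
Since the weights $\omega_\ell$ are nondecreasing, partial summation in
\eqref{halton} shows that, for all intervals $U,V\subset[0,1]$,
\begin{equation}\label{whalton}
\sum_{\ell\leq K}\omega_\ell\,\ind_U(u_\ell)\ind_V(\phi_3(\ell))
=W_K|U||V|+O\bigl(K^2(\log2K)^2\bigr).
\end{equation}
If $d$ is even, we take $U=U_\rho$ and $V=[0,1]$, multiply by
$h_\rho(0)=O(1)$, and integrate over $\rho$. This proves the lemma in that case.

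Let $d$ be odd. We claim that the supremum and the total variation of $h_\rho$
are $O(1)$, uniformly in $\rho$ and $Q$. On $(-\sqrt\rho,\sqrt\rho)$ the
function $h_\rho$ is a product of two bounded factors, and the first of them is
monotone on each half of the interval. If $b=0$, the second factor is monotone.
If $b\neq0$, it is a nondecreasing function of
$$
\frac{a\rho+c+b'y}{\sqrt{\rho-y^2}},\qquad\text{whose derivative in $y$ is}\qquad
\frac{b'\rho+(a\rho+c)y}{(\rho-y^2)^{3/2}}.
$$
This derivative changes sign at most once, and the claim follows.

A function with these properties is a difference of two monotone functions with
values in an interval $[0,O(1)]$. Each of these is the integral of the
indicators of its superlevel sets, which are intervals. Integrating
\eqref{whalton} over the levels, we obtain
$$
\sum_{\ell\leq K}\omega_\ell\,\ind_{U_\rho}(u_\ell)h_\rho(y_\ell)
=\frac{W_K}2|U_\rho|\int_{-1}^1h_\rho(y)\,dy+O\bigl(K^2(\log2K)^2\bigr).
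$$
It remains to integrate over $\rho$ and to use \eqref{polar} and
\eqref{polarM}.
\end{proof}

\section{The discrepancy estimate}

\begin{theorem}\label{main}
Let $d\geq4$. The sequence of Definition \ref{sequence} is infinite, and for
every $\eps>0$ and $N\geq1$ its first $N$ terms satisfy
$$
D_N\ll_{d,\eps}N^{-\theta_d+\eps}.
$$
\end{theorem}

\begin{proof}
Let $Q\in\mathcal Q$ be as in \eqref{quadric}. We check that the sets
$\Omega_\ell(Q)$ have the form required in Proposition \ref{count}. Take
$J_\ell:=[-1,\rho_\ell-y_\ell^2]\subset[-1,1]$. If $(a,b)\neq(0,0)$, take
$$
P(z):=\frac{a|z|^2+\langle b,z\rangle}{\max(|a|,|b|)}.
$$
The condition $Q(z,y_\ell)\geq0$ then reads $P(z)\geq t_\ell$ for some
$t_\ell\in\R$. Since $|P|\leq2$ on the unit ball, we may assume
$t_\ell\in[-3,3]$, and we take $I_\ell:=[t_\ell,3]$. If $(a,b)=(0,0)$, the
condition does not involve $z$. We then take $P(z):=|z|^2$, with
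$I_\ell:=[-3,3]$ if the condition holds and $I_\ell:=[2,3]$ if it does not. In
both cases $P$ is independent of $\ell$.

By \eqref{slices}, Proposition \ref{count}, and Lemma \ref{volume},
$$
\sum_{\ell\leq K}\#\{x\in Y_\ell:Q(x)\geq0\}
=2^{2m-d}\,W_K\,M(Q)+O(K^{2+\gamma+\eps}),
$$
uniformly in $Q$. For a cap $C$, let $Z_K(C)$ be the number of terms of the
first $K$ blocks that lie in $C$. Apply the last formula to $Q_+$ and $Q_-$,
and use \eqref{chart}. With $c_d':=2^{2m-d}c_d$, we get
\begin{equation}\label{blocks}
Z_K(C)=c_d'\,W_K\,\sigma(C)+O(K^{2+\gamma+\eps}),
\end{equation}
uniformly in $C$.

The whole sphere is a cap. Hence the number $N_K$ of terms in the first $K$
blocks is $c_d'W_K+O(K^{2+\gamma+\eps})$. Since $\gamma\leq1/4$, it follows
from \eqref{weights} that $N_K\asymp K^3$ for large $K$, so the sequence is
infinite. It also follows that $N_{K+1}-N_K\ll K^{2+\gamma+\eps}$.

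We may assume that $N$ is large, as $D_N\leq1$. Choose $K$ with
$N_K\leq N<N_{K+1}$. By \eqref{blocks}, every cap $C$ satisfies
$$
\bigl|\#\{j\leq N:p_j\in C\}-N\sigma(C)\bigr|
\leq|Z_K(C)-N_K\sigma(C)|+(N-N_K)\ll K^{2+\gamma+\eps}.
$$
Dividing by $N\asymp K^3$ gives $D_N\ll N^{-(1-\gamma)/3+\eps}$, and
$(1-\gamma)/3=\theta_d$.
\end{proof}

\begin{remark}\label{cost}
\begin{enumerate}
\item By Definition \ref{lattices} and \eqref{size}, the $\ell$-th block is
found by testing $O(\ell^2)$ points of the fixed lattice
$L_{k_1}^*\times L_{k_2}^*$. The first $N$ terms are thus produced by
$O(N\log 2N)$ arithmetic operations and comparisons in a number field that
depends only on $d$.
\item If distinct points are wanted, one may move $p_j$ by at most $1/j$. For
$j>\sqrt N$ the displacement is less than $N^{-1/2}$, so $D_N$ changes by
$O(N^{-1/2})$ and the theorem still holds.
\end{enumerate}
\end{remark}

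\section{Applications and sharpness}

\begin{corollary}\label{generator}
Let $d\geq4$ and $\eta>0$. There is a constant $C_{d,\eta}$ with the following
property. If $0<\delta<1$, if $r$ is an integer with
$$
r\geq\bigl(\theta_d^{-1}+\eta\bigr)\log_2(1/\delta)+C_{d,\eta},
$$
and if $j$ is uniformly distributed in $\{1,\ldots,2^r\}$, then
$|\mathbb P(p_j\in C)-\sigma(C)|\leq\delta$ for every cap $C$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $N=2^r$ and with $\eps$ defined by
$(\theta_d-\eps)^{-1}=\theta_d^{-1}+\eta$.
\end{proof}

The leading coefficient $\theta_d^{-1}$ lies between $3$ and $4$, whereas
Beck's lower bound forces a coefficient of at least $2d/(d+1)$. By Remark
\ref{cost}, the generator with the least admissible $r$ can be tabulated in
time $O_d(\delta^{-5})$ when $\eta=1/2$. The corollary concerns fixed $d$, and
it does not replace \cite{KothariMeka} when $d$ grows with $1/\delta$.

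The next result shows that the exponent in Theorem \ref{main} is exact for
$d\equiv1\pmod4$.

\begin{proposition}\label{sharp}
If $d\geq5$ is odd, the sequence of Definition \ref{sequence} satisfies
$D_N\gg_dN^{-1/3}$ for all large $N$.
\end{proposition}

\begin{proof}
Choose $K$ with $N_K\leq N<N_{K+1}$. For large $N$, \eqref{halton} provides an
index $K/2<\ell\leq K$ with $u_\ell\leq2^{-d}$ and $|y_\ell|\leq1/2$. Then
$Y_\ell$ contains $(z,y_\ell)$ for every $z\in\Lambda_\ell$ with $|z|\leq1/2$.
By averaging over translations, some ball of radius $1/4$ contains
$\gg\omega_\ell$ points of $\Lambda_\ell$. Subtracting one of these points from
the others shows that $\#Y_\ell\gg\omega_\ell\gg K^2$.

The set $\Phi_+(Y_\ell)$ lies in the hyperplane $X_d=y_\ell(1+X_{d+1})$ of
$\R^{d+1}$. The two closed caps bounded by this hyperplane have measures adding
up to $1$, while their counts add up to at least $N+\#Y_\ell$. Hence
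$2D_N\geq\#Y_\ell/N\gg N^{-1/3}$.
\end{proof}

\begin{question}
\begin{enumerate}
\item The loss $K^\gamma$ comes only from the term $G_2\Delta_{1,\ell}$ in the
proof of Proposition \ref{product}. Can it be avoided, so that the exponent
$1/3$ holds also for $d\equiv2,3\pmod4$?
\item Our proof uses no cancellation between different lattices. Is there an
explicit construction with exponent $1/2-\eps$ in every dimension?
\item Can the additive term in Corollary \ref{generator} be made $O(\log d)$,
at the cost of a larger absolute coefficient of $\log(1/\delta)$?
\end{enumerate}
\end{question}

\appendix

\chapter{Divisor estimates}

We keep the notation of Section \ref{fields}. The first lemma is standard. A
bound of this type is used in \cite{FraserHambrook}, where the argument is
attributed to Elkies.

\begin{lemma}\label{divisor}
Let $B\geq1$ and $0\neq\nu\in L$. Then
$$
\#\{\alpha\in L:|\alpha|\leq B,\ \nu\in\alpha L\}\ll(B|\nu|)^\eps.
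$$
\end{lemma}

\begin{proof}
We work in the ring of integers of $\Q(\lambda,i)$, a field of degree $2k$. The
ideal $(\alpha)$ divides $(\nu)$. There are at most $2k$ prime ideals above a
rational prime $p$, and the exponent of each in $(\nu)$ is at most the exponent
of $p$ in $\Nm\nu$. The number of ideal divisors of $(\nu)$ is therefore at
most the $2k$-th power of the number of divisors of $\Nm\nu\leq|\nu|^{2k}$.
This is $O(|\nu|^\eps)$.

If $0<|\alpha|\leq B$, then $\Nm\alpha\geq1$ gives
$B^{1-k}\leq|\alpha^{(j)}|\leq B$ for all $j$. Two such elements generating the
same ideal thus differ by a unit whose conjugates have absolute values in
$[B^{-k},B^k]$. By Dirichlet's unit theorem there are $O((\log2B)^{k-1})$ such
units.
\end{proof}

\begin{lemma}\label{energy}
For $B\geq1$, the equation $wv'=w'v$ has $O(B^{2k+\eps})$ solutions in
$w,v,w',v'\in\OO$ with $|w|,|v|,|w'|,|v'|\leq B$.
\end{lemma}

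\begin{proof}
The lattice $\OO$ has $O(B^k)$ points of length at most $B$. If both sides of
the equation vanish, then two of the variables vanish, and there are
$O(B^{2k})$ such solutions. Otherwise choose $w$ and $v'$ in $O(B^{2k})$ ways.
Then $0\neq wv'\in w'L$ and $|wv'|\leq B^2$, so Lemma \ref{divisor} leaves
$O(B^\eps)$ choices for $w'$. Finally, $v$ is determined.
\end{proof}

\chapter{Some geometric estimates}

\begin{lemma}\label{gauss}
Let $\Gamma\subset\R^p$, and suppose that every closed ball of radius $\rho>0$
contains at most $M$ points of $\Gamma$. Then, for all $x_0\in\R^p$ and $R>0$,
$$
\sum_{x\in\Gamma}\exp\left(-\frac{|x-x_0|^2}{R^2}\right)
\ll_pM\left(1+\frac R\rho\right)^p.
$$
\end{lemma}

\begin{proof}
For an integer $j\geq1$, the ball $|x-x_0|\leq jR$ is covered by
$O(j^p(1+R/\rho)^p)$ balls of radius $\rho$. The points with
$(j-1)R\leq|x-x_0|\leq jR$ therefore contribute
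$O\bigl(M(1+R/\rho)^pj^p\exp(-(j-1)^2)\bigr)$. Now sum over $j$.
\end{proof}

\begin{lemma}\label{density}
Let $P(z)=a|z|^2+\langle b,z\rangle$ on $\CC^m$, with $\max(|a|,|b|)=1$. For
every interval $J\subset\R$,
$$
\vol\{z\in\CC^m:|z|\leq2,\ P(z)\in J\}\ll_m|J|.
$$
\end{lemma}

\begin{proof}
If $|a|\leq1/8$, then $|b|=1$. On the ball $|z|\leq2$, the derivative of $P$ in
the direction $b$ is $1+2a\langle z,b\rangle\geq1/2$, and the bound follows
from Fubini's theorem.

If $|a|>1/8$, put $z_0:=-b/(2a)$, so that $|z_0|\leq4$ and
$P(z)=a|z-z_0|^2-a|z_0|^2$. On the set in question, $|z-z_0|^2$ lies in a
subinterval of $[0,36]$ of length at most $8|J|$. The bound follows because
$\vol\{z:|z-z_0|^2\leq t\}=\pi^mt^m/m!$ is a Lipschitz function of
$t\in[0,36]$.
\end{proof}

\backmatter
\begin{thebibliography}{99}

\bibitem{ABD}
C.~Aistleitner, J.~S.~Brauchart, and J.~Dick,
\emph{Point sets on the sphere $\Sp^2$ with small spherical cap discrepancy},
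Discrete Comput. Geom. \textbf{48} (2012), 990--1024.

\bibitem{BeckUpper}
J.~Beck,
\emph{Some upper bounds in the theory of irregularities of distribution},
Acta Arith. \textbf{43} (1984), 115--130.

\bibitem{BeckLower}
J.~Beck,
\emph{Sums of distances between points on a sphere---an application of the
theory of irregularities of distribution to discrete geometry},
Mathematika \textbf{31} (1984), 33--41.

\bibitem{BMO}
C.~Beltr\'an, J.~Marzo, and J.~Ortega-Cerd\`a,
\emph{A set of points with optimal $L^2$ spherical cap discrepancy},
preprint, 2026, arXiv:2609.27708.

\bibitem{BilykBrauchart}
D.~Bilyk and J.~S.~Brauchart,
\emph{On the lower bounds for the spherical cap discrepancy},
arXiv:2502.15984.

\bibitem{BrauchartGrabner}
J.~S.~Brauchart and P.~J.~Grabner,
\emph{Distributing many points on spheres: minimal energy and designs},
J. Complexity \textbf{31} (2015), 293--326.

\bibitem{Chazelle}
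B.~Chazelle,
\emph{The discrepancy method: randomness and complexity},
Cambridge University Press, 2000.

\bibitem{FHM}
D.~Ferizovi\'c, J.~Hofstadler, and M.~Mastrianni,
\emph{The spherical cap discrepancy of HEALPix points},
arXiv:2203.07552.

\bibitem{FraserHambrook}
R.~Fraser and K.~Hambrook,
\emph{Explicit Salem sets in $\R^n$},
Adv. Math. \textbf{416} (2023), arXiv:1909.04581.

\bibitem{Gotze}
F.~G\"otze,
\emph{Lattice point problems and values of quadratic forms},
Invent. Math. \textbf{157} (2004), 195--226.

\bibitem{Halton}
J.~H.~Halton,
\emph{On the efficiency of certain quasi-random sequences of points in
evaluating multi-dimensional integrals},
Numer. Math. \textbf{2} (1960), 84--90.

\bibitem{KRS}
Z.~S.~Karnin, Y.~Rabani, and A.~Shpilka,
\emph{Explicit dimension reduction and its applications},
SIAM J. Comput. \textbf{41} (2012), 219--249.

\bibitem{Kaufman}
R.~Kaufman,
\emph{On the theorem of Jarn\'{\i}k and Besicovitch},
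Acta Arith. \textbf{39} (1981), 265--267.

\bibitem{KothariMeka}
P.~Kothari and R.~Meka,
\emph{Almost optimal pseudorandom generators for spherical caps},
Proc. 47th ACM Symposium on Theory of Computing, 2015; full version
arXiv:1411.6299.

\bibitem{Leopardi}
P.~Leopardi,
\emph{Diameter bounds for equal area partitions of the unit sphere},
Electron. Trans. Numer. Anal. \textbf{35} (2009), 1--16.

\bibitem{LPS}
A.~Lubotzky, R.~Phillips, and P.~Sarnak,
\emph{Hecke operators and distributing points on the sphere~I},
Comm. Pure Appl. Math. \textbf{39} (1986), S149--S186.

\bibitem{Magyar}
\'A.~Magyar,
\emph{On the distribution of lattice points on spheres and level surfaces of
polynomials},
J. Number Theory \textbf{122} (2007), 69--83.

\bibitem{Montgomery}
H.~L.~Montgomery,
\emph{Ten lectures on the interface between analytic number theory and harmonic
analysis},
CBMS Regional Conference Series in Mathematics, vol.~84, Amer. Math. Soc., 1994.

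\bibitem{Niederreiter}
H.~Niederreiter,
\emph{Random number generation and quasi-Monte Carlo methods},
SIAM, 1992.

\bibitem{Vaaler}
J.~D.~Vaaler,
\emph{Some extremal functions in Fourier analysis},
Bull. Amer. Math. Soc. \textbf{12} (1985), 183--216.

\bibitem{ZhuDick}
H.~Zhu and J.~Dick,
\emph{Discrepancy bounds for deterministic acceptance-rejection samplers},
Electron. J. Stat. \textbf{8} (2014), 678--707.

\end{thebibliography}
\end{document}
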